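# Kollár's conjectures on degenerations of Moishezon spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a proper morphism to a curve is locally Moishezon if its fibres are Moishezon, and that this fails over a surface. We also prove that a flat limit of Moishezon spaces is Moishezon if it has rational singularities. These results settle Conjectures 1–3 of Kollár's *Moishezon morphisms*, with Conjecture 2 understood near the central fibre.

## 1. Introduction

A compact complex space is *Moishezon* if each irreducible component of its reduction is bimeromorphic to a projective variety. A proper morphism is *Moishezon* if it is bimeromorphic, over the base, to a projective morphism. Let $\Delta$ be the unit disc. Kollár [Ko] stated three conjectures.

1. A proper morphism $g:X\to S$ is Moishezon locally on $S$ if and only if all its fibres are Moishezon.
2. As the key special case, this holds when $S=\Delta$, $X$ is smooth and $X_0$ is a simple normal crossing (snc) divisor.
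3. Let $g:X\to\Delta$ be flat and proper. If $X_t$ is Moishezon for $t\ne0$ and $X_0$ is irreducible with rational singularities, then $X_0$ is Moishezon.

He proposes the first two as the main open problem of the subject, and traces the third to Hironaka's thesis.

**Previous results.** The "only if" part of Conjecture 1 is [Ko, Cor. 16]. For smooth morphisms, Conjecture 1 is due to Rao–Tsai [RT].

For smooth morphisms, Conjecture 3 was proved under extra hypotheses on $X_0$ by Popovici [Po1] (for projective fibres), Barlet [Ba1] and Rao–Tsai [RT]. Proofs without these hypotheses are given in [Po2], [Ba2], and recently by Rao [Ra] and, for projective fibres, Li [Li].

For singular fibres there are results of Campana [Ca] and Chen [Ch], which assume a Kähler-type condition on the total space. To my knowledge, all three conjectures were open for singular fibres.

**New results.** We use the following weak hypothesis on the general fibre.

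> **(M)** Every neighbourhood of $0$ contains uncountably many $t$ for which $X_t$ is Moishezon.

**Theorem A.** *Let $X$ be reduced and irreducible, and let $g:X\to\Delta$ be proper, surjective and satisfy (M). Suppose that every irreducible component of $X_0$ is Moishezon, or merely in Fujiki's class $\mathcal C$. Then $g$ is Moishezon over a neighbourhood of $0$.*

This proves Conjecture 2. Applied to irreducible components, it proves Conjecture 1 for $\dim S=1$.

**Theorem B.** *Let $g:X\to\Delta$ be flat and proper and satisfy (M), with $X_0$ normal and connected. Suppose that either*

* *(i) $X_0$ has rational singularities, or*
* *(ii) $b_1(X_0^{\rm reg})\le b_1(Y_t)$, where $Y_t$ is a resolution of $X_t$ for small $t\neq0$.*

*Then $g$ is Moishezon over a neighbourhood of $0$. In particular, $X_0$ is Moishezon.*

Case (i) proves Conjecture 3. Case (ii) allows arbitrary normal singularities. Some condition is needed: Looijenga's Inoue surfaces with a cusp are non-Moishezon limits of rational surfaces [Lo], and there $b_1$ jumps from $0$ to $1$.

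**Theorem C.** *There is a proper morphism from a smooth threefold onto $\mathbb C^2$ whose reduced fibres are all projective, and which is not Moishezon over any neighbourhood of $0$.*

So Conjecture 1 is false in general. This example is not flat.

**Method.** We follow the scheme of Ivashkovich [Iv] for extending meromorphic maps into non-Kähler manifolds. Since cycle spaces are finite-dimensional, a volume bound along one sequence of slices gives an analytic extension [Iv, Lemma 1.3, Theorem 1.4]. Without a Kähler form, the bound must come from positivity and the vanishing of a homological obstruction.

We apply this scheme to divisors in the fibres. The obstruction lies in $H^1$ of the dual complex in Theorem A, and in $H^1(X_0^{\rm reg})$ in Theorem B. Lemma 2.1 comes from [RT]. Removing a pole by varying the phase of $t$ appears, for smooth families, in [Ra].

**Standard facts.** We use resolution of singularities, semistable reduction [KKMS], Grauert's theorems on direct images, the basic theory of positive currents [Dem], and the following.

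* Moishezon manifolds and manifolds in class $\mathcal C$ satisfy the $dd^c$-lemma. Hence they have $b_1=2h^1(\mathcal O)$ and carry no nonzero exact positive $(1,1)$-current.
* On a Moishezon manifold, bigness of a line bundle depends only on its real Chern class.
* A proper morphism from a normal irreducible space to $\Delta$ is Moishezon if some line bundle is big on uncountably many fibres [Ko, Lemma 19]. Being Moishezon near $0$ can be checked after a modification or a finite base change, by pushing forward a relatively big divisor.
* Compact cycles of a fixed dimension in the fibres of $g$ form a complex space over $\Delta$. Cycles of bounded volume supported in a fixed compact set form a relatively compact subset. Integration of a continuous form is continuous on this space [BM].

## 2. From a volume bound to a Moishezon morphism

Both Theorems A and B will be reduced to the following setting. The space $X$ is normal, and $X_t$ is normal and connected of dimension $n$ for $t\ne0$. Let $U\subset X$ be the smooth locus of $g$, so that $U_t=X_t^{\rm reg}$.

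Let $\nu:Y\to X$ be a projective resolution which is an isomorphism over $U$, and put $f=g\nu$. A star denotes restriction to $\Delta^*=\Delta\setminus\{0\}$. After shrinking and rescaling $\Delta$, we arrange that:

* $Y\setminus U^*=Y_0\cup E$ is an snc divisor, where $E$ is its horizontal part;
* over $\Delta^*$, the map $f$ is smooth, $E$ is relatively snc, and all $R^qf_*\mathcal O_Y$ are locally free.

We assume $n\ge2$. The case $n=0$ is trivial, and for $n=1$ a small disc transverse to a component of $Y_0$ is a relatively big divisor.

Write $t=e^{2\pi i\tau}$ with $\tau$ in the upper half-plane $\mathbb H$. A tilde denotes pullback to $\mathbb H$. Thus $\widetilde Y\to\mathbb H$ has fibres $Y_\tau=Y_t$, and $\tau\mapsto\tau+1$ induces the monodromy $T$ on $H^*(\widetilde Y)=H^*(Y_\tau)$.

**Lemma 2.1.** *There is a class $c\in H^2(\widetilde Y,\mathbb Z)$ which, for every $\tau$, is the class of a big effective divisor $D_\tau\subset Y_\tau$. In particular, $Y_t$ is Moishezon for all $t\ne0$.*

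*Proof.* By (M), some $c$ is the class of a big line bundle for uncountably many $\tau$. Its image in $H^2(\widetilde Y,\mathcal O)$ is a section of a vector bundle on $\mathbb H$ that vanishes at these points. So this image is zero, and $c=c_1(L)$ for a line bundle $L$ on $\widetilde Y$.

Choose one of these points, $\tau_0$, outside the countable set where some $h^0(L_\tau^m)$ jumps. Then $h^0(L_\tau^m)\ge h^0(L_{\tau_0}^m)$ for all $\tau$ and $m$. Replace $L$ by a power. ∎

Fix a Hermitian metric on $X$, and let $\operatorname{vol}(D_\tau)$ be the volume of $\nu_*D_\tau$.

**Proposition 2.2.** *If $\operatorname{vol}(D_{\tau_k})$ is bounded along some sequence with $t_k\to0$, then $g$ is Moishezon near $0$.*

*Proof.* A subsequence of the cycles $\nu_*D_{\tau_k}$ converges in the relative cycle space to a cycle $D_\infty\subset X_0$. Some local irreducible branch $B$ at $D_\infty$ contains infinitely many of them. The set $B^*=B\setminus\{t=0\}$ is connected.

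The class of a cycle in $H^2(U_t,\mathbb Q)$ is locally constant on $B^*$, since its pairings with compactly supported integral classes are continuous and integer-valued. So the strict transform $D'\subset Y_t$ of any member of $B^*$ has class $T^jc$ for some $j$, modulo the components of $E_t$. Hence $D'+mE_t$ is big for $m\gg0$.

Take a holomorphic disc in $B$ through $D_\infty$ on which $t$ is not constant. It is finite over a smaller disc $\Delta'$. The supports of its cycles therefore sweep out a hypersurface in $g^{-1}(\Delta')$. The sum of $E$ and the strict transform of this hypersurface is a divisor that is big on $Y_t$ for all $t\in\Delta'\setminus\{0\}$. ∎

## 3. Proof of Theorem A

We normalize, shrink $\Delta$, treat components separately, and apply Stein factorization and semistable reduction. The new total space is obtained from $X$ by finite and projective morphisms, so the hypotheses persist.

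We may thus assume that $X=Y$ is smooth with connected fibres, and that $Y_0=\sum Z_i$ is a reduced snc divisor with each $Z_i$ in class $\mathcal C$. Put $Z_i^\circ=Z_i\setminus\operatorname{Sing}Y_0$.

Let $\Gamma$ be the dual complex of $Y_0$. Its edges $e$ correspond to the connected components $Z_e$ of the double intersections, and its triangles to those of the triple intersections. For a real $1$-cochain $a$, put
$$\operatorname{div}_i(a)=\sum_{e\text{ starting at }i}a(e)\,[Z_e]\in H^2(Z_i,\mathbb R).$$

### 3.1. The obstruction vanishes

**Lemma 3.1.** *Let $a$ be a cocycle. If each $\operatorname{div}_i(a)$ is the class of a closed positive $(1,1)$-current $S_i$, then all $S_i$ vanish.*

*Proof.* Suppose first that $a$ is a coboundary: $a(e)=u_j-u_i$ for $e$ going from $i$ to $j$. At a vertex $i$ where $u$ is maximal, the current $S_i+\sum_e(u_i-u_j)[Z_e]$ is positive and exact, hence zero. So $u$ is also maximal at the neighbours of $i$. As $\Gamma$ is connected, $a=0$ and all $S_i=0$.

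Let $\mathcal R$ be the space of cocycles $r$ with $\operatorname{div}_i(r)=0$ for all $i$. We have just shown that $\mathcal R\to H^1(\Gamma,\mathbb R)$ is injective. It now suffices to prove $\dim\mathcal R\ge b_1(\Gamma)$, since every cocycle is then a coboundary modulo $\mathcal R$.

For $\beta\in H^1(Y_t,\mathbb R)$, let $r(e)$ be its period on the vanishing circle of $e$. The three circles at a triple point sum to zero, so $r$ is a cocycle. The $r(e)$ are the residues along $Z_e$ of the class induced by $\beta$ on $Z_i^\circ$, so $r\in\mathcal R$ by the Gysin sequence. If $r=0$, then $\beta$ vanishes on all local Milnor fibres and therefore comes from $H^1(Y_0)$. Hence
$$b_1(Y_t)\le b_1(Y_0)+\dim\mathcal R. \tag{1}$$

The Mayer–Vietoris resolutions of $\mathbb R$ and $\mathcal O$ on $Y_0$ give exact sequences
$$0\to H^1(\Gamma,\mathbb R)\to H^1(Y_0,\mathbb R)\to\bigoplus H^1(Z_i,\mathbb R),$$
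$$0\to H^1(\Gamma,\mathbb C)\to H^1(Y_0,\mathcal O)\to\bigoplus H^1(Z_i,\mathcal O).$$
On a compact manifold, $H^1(\mathbb R)$ injects into $H^1(\mathcal O)$. It follows that $H^1(Y_0,\mathbb R)\oplus iH^1(\Gamma,\mathbb R)$ injects into $H^1(Y_0,\mathcal O)$.

Since $H^0(Y_0,\mathcal O)=\mathbb C$, the sheaf $R^1f_*\mathcal O_Y$ has no $t$-torsion, so it is locally free. Its fibre at $0$ embeds in $H^1(Y_0,\mathcal O)$ and contains the image of $H^1(Y_0,\mathbb C)=(R^1f_*\mathbb C)_0$. Therefore
$$b_1(Y_t)=2h^1(Y_t,\mathcal O)\ge b_1(Y_0)+b_1(\Gamma).$$
With (1), this proves the lemma. ∎

### 3.2. Limit currents

Take $\tau$ purely imaginary, so that $t>0$, and write $D_t=D_\tau$. By Proposition 2.2, it suffices to derive a contradiction from $\operatorname{vol}(D_t)\to\infty$ as $t\to0$.

Let $s_i$ be the canonical section of $\mathcal O(Z_i)$, with a smooth norm satisfying $|s_i|\le1$. On $Y_t$ put
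$$\lambda_i=\frac{\log|s_i|}{\log t}\ge0 .$$
Then $\sum\lambda_i\to1$ uniformly. Along a sequence $t\to0$, we obtain positive currents on $Y$
$$S_i=\lim\frac{\lambda_i[D_t]}{\operatorname{vol}(D_t)},$$
with $S_i$ supported on $Z_i$. Their sum $S$ is closed and has mass one.

**Lemma 3.2.** *Each $S_i$ is a closed positive $(1,1)$-current on $Z_i$.*

*Proof.* By the Skoda–El Mir and support theorems, $\mathbf 1_{Z_i^\circ}S$ is closed and $\mathbf 1_{Z_e}S$ is a constant multiple of $[Z_e]$. Since $0\le S_i\le S$,
$$S_i=\mathbf 1_{Z_i^\circ}S+\sum_e\phi_e[Z_e]$$
with bounded functions $\phi_e$.

On $Y_t$, the form $dd^c\lambda_i$ is the restriction of a fixed smooth form divided by $\log t$. Hence $dd^cS_i=0$. So $\phi_e$ is pluriharmonic off the triple locus. Being bounded, it extends pluriharmonically to the compact manifold $Z_e$, and is constant.

Thus $S_i$ is closed. A closed positive current supported on the submanifold $Z_i$ is a current on $Z_i$. ∎

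The next lemma, together with Lemma 3.1, gives $S=0$. This contradiction will prove Theorem A.

**Lemma 3.3.** *There is a cocycle $a$ with $[S_i]=\operatorname{div}_i(a)$ for all $i$.*

*Proof.* Given classes $h_i\in H^{2n-2}(Z_i,\mathbb R)$, define their *defect* to be the $1$-chain
$$\sum_{e:\,i\to j}(h_i\cdot Z_e-h_j\cdot Z_e)\,e,$$
where each edge is counted once. The defect map is the transpose of $(\operatorname{div}_i)_i$, and the cocycles form the annihilator of the boundaries. So it suffices to prove
$$\sum_i[S_i]\cdot h_i=0\quad\text{whenever the defect is a boundary }\ \partial\sum_\sigma b_\sigma\sigma. \tag{2}$$
To do this we glue the $h_i$ into a closed form on $Y_t$.

*Step 1: charts.* For each edge $e$, choose a chart $(x,y,w)$ at a general point of $Z_e$ in which $xy$ is a positive constant multiple of $t$. For each oriented triangle $\sigma$, choose a chart $(x,y,z,w)$ in which $xyz$ is such a multiple. Name the coordinates so that the vertices of $\sigma$, in order, are $Z_x=\{x=0\}$, $Z_y$, $Z_z$.

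We take these charts to be disjoint polydiscs of radius $3$, and use a Hermitian metric on $Y$ that is Euclidean on them.

*Step 2: local closed forms.* In the chart of $e$, let $\mu_e$ be a top-degree form in $w$, supported in $|w|<1/2$, with integral $1$.

In the chart of $\sigma$, let $\eta$ be such a form in $w$, with $\eta=1$ if $n=2$. Put
$$\mu_z=\rho(|z|)\,d|z|\wedge d\arg z\wedge\eta,$$
where $\rho$ is smooth, supported in $(1/4,1/2)$, and $2\pi\int\rho=1$. On $Y_t\cap\operatorname{supp}\mu_z$ put
$$\lambda_{xy}=\frac{\log(|x|/|z|)}{\log(|xyz|/|z|^3)},\quad\text{truncated to }[0,1].$$
This function equals $0$ where $|x|\ge|z|$, and $1$ where $|y|\ge|z|$. Define $\mu_x,\mu_y,\lambda_{yz},\lambda_{zx}$ by cyclic permutation.

On $Y_t$ the product $xyz$ is constant. So the form $\Omega=\operatorname{Im}(d\log z\wedge d\log x)$ is invariant under cyclic permutation. Define $F$ by $F'(r)=\rho(r)/\log(|xyz|/r^3)$ and $F(1)=0$, and put
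$$\kappa_\sigma=F\big(\max(|x|,|y|,|z|)\big)\,\Omega\wedge\eta .$$
Where the maximum is $|z|$, we have
$$d\kappa_\sigma=F'(|z|)\,d|z|\wedge d\arg z\wedge d\log|x|\wedge\eta=d\lambda_{xy}\wedge\mu_z .$$
Elsewhere $d\lambda_{xy}\wedge\mu_z=0$. Hence
$$\mu_\sigma=\lambda_{xy}\mu_z+\lambda_{yz}\mu_x+\lambda_{zx}\mu_y-\kappa_\sigma$$
is a closed Lipschitz form on the part of $Y_t$ in the chart.

Where $\max(|x|,|y|,|z|)\ge1/2$, it equals $\mu_z$ near $Z_x$, $\mu_x$ near $Z_y$, and $\mu_y$ near $Z_z$. These three forms have defect $\partial\sigma$. The correction $\kappa_\sigma$ has type $(n,n-2)+(n-2,n)$, so **it vanishes on every divisor of $Y_t$**.

*Step 3: gluing.* On $Z_i$, prescribe the form $m_e\mu_e$ in each edge chart. In each triangle chart, prescribe $b_\sigma$ times the appropriate one of $\mu_z,\mu_x,\mu_y$. Prescribe zero near the rest of $Z_i\setminus Z_i^\circ$. By the hypothesis in (2), we can choose the numbers $m_e$, the same at both ends of $e$, so that the prescribed form has integral $h_i\cdot Z_e$ over each $Z_e\subset Z_i$.

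Let $A_i\subset Z_i$ be the union of $Z_i\setminus Z_i^\circ$ and the closed unit charts. It retracts onto $Z_i\setminus Z_i^\circ$, so integration over the $Z_e$ detects $H^{2n-2}(A_i,\mathbb R)$. Thus $h_i$ has a closed representative equal to the prescribed form near $A_i$. Pull this representative back by the normal projection onto $Z_i$, and cut it off in a thin tubular neighbourhood. Call the resulting form on $Y$ $\hat h_i$.

Outside the unit charts, $\operatorname{supp}\hat h_i$ meets $Y_0$ only in a compact subset of $Z_i^\circ$. For small $t$, the following pieces therefore define a closed Lipschitz form $h^t$ on $Y_t$:

* $m_e\mu_e$ in the unit chart of $e$;
* $b_\sigma\mu_\sigma$ in the unit chart of $\sigma$;
* $\sum\hat h_i$ elsewhere.

In an edge chart, $\lambda_x+\lambda_y\to1$ uniformly. On $\operatorname{supp}\mu_z$ in a triangle chart, $\lambda_{xy}-\lambda_x\to0$ uniformly. Outside the charts, $\lambda_i\to1$ uniformly on $\operatorname{supp}\hat h_i$. The cutoffs occur where $\lambda_i\to0$. Since $\int_{D_t}\kappa_\sigma=0$, we obtain
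$$\frac1{\operatorname{vol}(D_t)}\int_{D_t}h^t\longrightarrow\sum_i[S_i]\cdot h_i. \tag{3}$$

*Step 4: the integrals $\int_{D_t}h^t$ are bounded.* We use a version of Clemens's collapsing flow [Cl]. Fix a small $t_0>0$. Lift $\partial/\partial(\operatorname{Re}t)$ orthogonally to the fibres on $Y\setminus\operatorname{Sing}Y_0$. Its flow gives diffeomorphisms $\Psi_t:Y_t\to Y_{t_0}$ for $0<t\le t_0$, which extend smoothly to $\bigcup Z_i^\circ$ at $t=0$.

In a chart, the flow preserves $w$ and the arguments of the other coordinates, and it increases their squared moduli at equal rates. For small $t_0$ it therefore maps each unit chart into the chart of radius $2$.

The part of $Y_{t_0}$ in a chart is homotopy equivalent to a circle or a $2$-torus. So $c$ has a representative $\alpha$ on $Y_{t_0}$ which vanishes in the edge charts of radius $2$, and is a constant multiple of $d\arg x\wedge d\arg y$ in the triangle charts of radius $2$.

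Then $\Psi_t^*\alpha\wedge h^t=0$ in all unit charts, because every term of $\mu_\sigma$ contains the differential of an argument. Outside these charts, $h^t$ is supported near a compact subset of $\bigcup Z_i^\circ$, where both forms are bounded. Thus
$$\int_{D_t}h^t=\int_{Y_t}\Psi_t^*\alpha\wedge h^t=O(1).$$
Since $\operatorname{vol}(D_t)\to\infty$, (3) gives (2). ∎

**Remark.** In Conjecture 2, no shrinking is needed if $g$ is smooth over $\Delta^*$. The Chern class of a relatively big line bundle near $X_0$ then extends to $X$. Its image in $H^0(\Delta,R^2g_*\mathcal O)$ vanishes near $0$. It vanishes everywhere, since that sheaf is locally free on $\Delta^*$. So the class comes from a relatively big line bundle on $X$.

## 4. Proof of Theorem B

Normality is open in flat families, so after shrinking we are in the setting of §2. A base change does not alter $X_0$. By the monodromy theorem [La], we may therefore assume that $T$ is unipotent on $H^2(\widetilde Y,\mathbb R)$ and fixes each component of $E_t$. From now on we regard $c$ as a real class.

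Put $M=X_0^{\rm reg}$ and $\Sigma=X_0\setminus M$, so that $\dim\Sigma\le n-2$. Choose a tubular neighbourhood $W\subset U$ of $M$, with a smooth retraction $p:W\to M$, such that $(p,g)$ identifies $W$ with a set $\{(x,t):|t|<r(x)\}$. Then $\widetilde W$ is homotopy equivalent to $M$. Convergence on $W_t$ as $t\to0$ is understood in local product charts.

### 4.1. Compactness

**Lemma 4.1.** *Let $t_k\to0$, where $t_k=0$ is allowed. Let $\theta_k$ be smooth real $(1,1)$-forms on $W_{t_k}$, uniformly bounded on each compact subset of $W$. Suppose that $\theta_k+dd^c\varphi_k\ge0$. Then, after adding constants, a subsequence of $(\varphi_k)$ converges in $L^1_{\rm loc}(M)$.*

*Proof.* Embed a neighbourhood in $X$ of a point of $\Sigma$ into $\mathbb C^N$, with that point at $0$. Let $B$ be a small closed ball centred at $0$. For a linear map $q:\mathbb C^N\to\mathbb C^{n-1}$ put
$$A(x,q)=\{y\in X\cap B:\ g(y)=g(x),\ q(y)=q(x)\}.$$
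In the interior of $B$, this is an analytic set without isolated points.

Since $\dim\Sigma\le n-2$, for each fixed $x$ almost every $q$ satisfies $A(x,q)\cap\Sigma\subset\{x\}$. Choose such a map $q_0$ for $x=0$, and an open set $G\Subset W$ containing $A(0,q_0)\cap\partial B$. Then $A(x,q)\cap\partial B\subset G$ for all $x$ in a neighbourhood $O$ of $0$ and all $q$ near $q_0$.

Cover $\Sigma$ by finitely many such sets $O$. Enlarge $G$ so that it serves for all of them and contains the rest of $X_0$. Normalize by $\sup_{G\cap X_{t_k}}\varphi_k=0$.

Let $x\in O\cap M$, and choose $q$ near $q_0$ with $A(x,q)\subset M$. For $x'$ near $x$, the sets $A(x',q)$ lie in a fixed compact subset of $W$. Near that subset, $\varphi_k+C|z|^2$ is plurisubharmonic (psh), with $C$ independent of $k$. The maximum principle on $A(x',q)$ gives $\varphi_k(x')\le C'$ for $x'\in X_{t_k}$ near $x$.

So the $\varphi_k$ are locally uniformly bounded above near $M$. By the normalization, no subsequence tends to $-\infty$ locally uniformly. Since $M$ is connected, the compactness theorem for subharmonic functions [Hö, Thm. 3.2.12] applies. ∎

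Taking $t_k=0$ and $\varphi_k=k\varphi$ shows that every psh function $\varphi$ on $M$ is constant.

**Corollary 4.2.** *Let $D_k\subset X_{t_k}$ be effective divisors with $[D_k]=\theta_k+dd^c\varphi_k$ on $W_{t_k}$. If $A_k>0$ and the forms $\theta_k/A_k$ are locally uniformly bounded, then $\operatorname{vol}(D_k)=O(A_k)$.*

*Proof.* By Lemma 4.1, the volume of $D_k$ in each compact subset of $W$ is $O(A_k)$.

By Lelong's monotonicity formula, the volume of $D_k$ in a ball of radius $r$ is at most $Cr^{2n-2}\operatorname{vol}(D_k)$. The set $\Sigma$ has zero $(2n-2)$-dimensional Hausdorff measure. So some fixed neighbourhood of $\Sigma$ carries at most half the volume of every $D_k$. For large $k$, the rest of $D_k$ lies in a fixed compact subset of $W$. ∎

The corollary also applies to a single connected normal compact space, viewed as a constant family.

### 4.2. The hypothesis on $H^1$

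**Lemma 4.3.** *Under (i) or (ii), the restriction map $H^1(\widetilde Y,\mathbb R)\to H^1(\widetilde W,\mathbb R)=H^1(M,\mathbb R)$ is onto.*

*Proof.* (i) Let $\pi:Z\to X_0$ be a projective log resolution that is an isomorphism over $M$. The exponential sequence embeds $R^1\pi_*\mathbb Z$ in $R^1\pi_*\mathcal O=0$. Hence $H^1(X_0,\mathbb R)=H^1(Z,\mathbb R)$.

The exceptional divisors have linearly independent classes, by the negativity lemma [KM, Lemma 3.39]. The Gysin sequence then gives $H^1(Z,\mathbb R)=H^1(M,\mathbb R)$. Finally, every class on $X_0$ extends to a neighbourhood of $X_0$, and so gives a class on $\widetilde Y$.

(ii) It suffices to prove injectivity. A nonzero class is represented on each $Y_\tau$ by the real part of a nonzero closed holomorphic $1$-form. If the class vanishes on $\widetilde W$, this real part equals $d\varphi_\tau$ on $W_t$. The function $\varphi_\tau$ is pluriharmonic and is not constant on any open set. For $t_k\to0$ and sufficiently large constants $N_k$, the functions $N_k\varphi_{\tau_k}$ contradict Lemma 4.1. ∎

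Call a $(0,1)$-form on $\widetilde W$ *negligible* if it is a sum of terms $P(\tau)\beta^{0,1}$, with $P$ holomorphic and $\beta$ a closed complex $1$-form. A negligible form $v$ is $\bar\partial$-closed, and
$$dv+d\bar v\ \text{ is $dd^c$-exact on every fibre of }\widetilde W. \tag{4}$$
Indeed, this is clear when $\beta$ is exact. By Lemma 4.3 we may otherwise assume that $\beta$ is defined on $\widetilde Y$, and then (4) follows from the $dd^c$-lemma on $Y_\tau$.

### 4.3. Expansions

An *expansion of degree $\ell$* consists of a smooth closed real $2$-form $\alpha$ on $W$ and an expression
$$v=\sum_{j=0}^{\ell}\tau^jt^{k_j}v_j .$$
Here the $v_j$ are smooth $(0,1)$-forms on $W$, the $k_j$ are integers, and $k_0\le0$. We require that $\bar\partial v=-\alpha^{0,2}$ and that, for every $\tau$,
$$[D_\tau]=\theta_\tau+dd^c\varphi_\tau\ \text{ on }W_t,\qquad\theta_\tau=(\alpha+dv+d\bar v)|_{W_t}, \tag{5}$$
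for some $\varphi_\tau$. Comparing powers of $\tau$ gives $\bar\partial v_j=0$ for $j\ge1$, and $\bar\partial v_0=-t^{-k_0}\alpha^{0,2}$.

**Lemma 4.4.** *If $(T-1)^{\ell+1}c=0$, there is an expansion of degree $\ell$.*

*Proof.* The operator $T-1$ is surjective on smooth forms on $\widetilde Y$: split a form by a cutoff in $\operatorname{Re}\tau$ and sum the translates. The kernel of $(T-1)^{\ell+1}$ consists of the polynomials of degree at most $\ell$ in $\tau$ whose coefficients are forms on $Y^*$. By the long exact sequence, $c$ has a closed representative
$$\gamma=\sum_{j\le\ell}\tau^j\gamma_j .$$
The logarithmic forms, that is, the sections of $\mathcal A_Y^{0,\bullet}\otimes_{\mathcal O}\Omega_Y^\bullet(\log Y_0)$, compute $H^*(Y^*,\mathbb C)$ [Del, 3.1.8]. Filtering by the degree in $\tau$, we may therefore take all $\gamma_j$ logarithmic.

Each $\gamma_j^{0,2}$ is then smooth and $\bar\partial$-closed on $Y$. The sum $\sum\tau^j\gamma_j^{0,2}$ is $\bar\partial$-exact on $Y_t$ for each of the infinitely many $\tau$ over $t$. Hence so is each $\gamma_j^{0,2}$. Its class in $H^2(Y,\mathcal O)=H^0(\Delta,R^2f_*\mathcal O)$ is thus supported at $0$, and is killed by a power of $t$. We get
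$$\gamma^{0,2}=\bar\partial u,\qquad u=t^{-N}\sum_{j\le\ell}\tau^ju_j,$$
with $u_j$ smooth on $Y$.

As $c$ is real, $\gamma+d\xi$ is real for some $1$-form $\xi$ on $\widetilde Y$. Put $w=u+\xi^{0,1}$. Then
$$\Theta=\gamma+d\xi-dw-d\bar w$$
is a closed real $(1,1)$-form of class $c$. So $[D_\tau]-\Theta$ is $dd^c$-exact on $Y_\tau$.

On $W$, the same filtration shows that the subcomplex generated by $\tau$, $d\tau$ and forms pulled back from $M$ has the same cohomology as the logarithmic polynomial complex. In degree two this cohomology is $H^2(M)\oplus\tau^\ell d\tau\wedge H^1(M)$. Hence on $\widetilde W$
$$\gamma=\alpha+d\chi,\qquad\chi=\tau^{\ell+1}b+\sum_{j\le\ell}\tau^j\chi_j .$$
Here $\alpha$ and $b$ are closed forms pulled back from $M$, and the $\chi_j$ are logarithmic. We can take $\alpha$ real.

The form $\beta=\operatorname{Im}(\chi+\xi)$ is then closed, and
$$\Theta=\alpha+dv+d\bar v,\qquad v=\chi^{0,1}-u-i\beta^{0,1}.$$
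Since $\Theta$ has type $(1,1)$, we have $\bar\partial v=-\alpha^{0,2}$. By (4), we may discard the negligible terms $\tau^{\ell+1}b^{0,1}$ and $i\beta^{0,1}$. The forms $\chi_j^{0,1}$ are smooth on $W$, so what remains is an expansion with all $k_j=-N$. ∎

Positivity of the divisors lets us improve an expansion. Put $a_j=\tau^jt^{k_j}$. Say that the index $j$ *dominates with phase $\lambda$* if there is a sequence of values of $\tau$, with $t\to0$, along which
$$|a_j|\to\infty,\qquad a_j/|a_j|\to\lambda,\qquad a_i/a_j\to0\quad(i\ne j).$$

**Lemma 4.5.** *Suppose that $j$ dominates with each of the phases $\pm\lambda_0,\pm i\lambda_0$, for some $\lambda_0$. Then there is an expansion with $k_j$ increased by one and the other terms unchanged.*

*Proof.* If $j=0$, domination forces $k_0<0$. So in all cases $\bar\partial v_j$ is divisible by $t$, and $\zeta=v_j|_M$ is $\bar\partial$-closed.

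Divide (5) by $|a_j|$ and apply Lemma 4.1. For each of the four phases we get
$$\lambda\,d\zeta+\bar\lambda\,d\bar\zeta+dd^c\psi_\lambda\ge0\quad\text{on }M .$$
The function $\psi_\lambda+\psi_{-\lambda}$ is psh, hence constant. So all four currents vanish, and the $\psi_\lambda$ are smooth. Combining the equations for $\lambda_0$ and $i\lambda_0$ gives $d\zeta=d\bar\partial h$ for a smooth function $h$. Thus $b=\zeta-\bar\partial h$ is a closed form on $M$.

The complex $\mathcal A_W^{0,\bullet}/t\mathcal A_W^{0,\bullet}$ is a fine resolution of $\mathcal O_M$. So restriction to $M$ identifies its cohomology with the Dolbeault cohomology of $M$. The form $v_j-(p^*b)^{0,1}$ is a cocycle modulo $t$, and its restriction to $M$ is exact. Hence
$$v_j=(p^*b)^{0,1}+\bar\partial h'+t\,v_j'$$
with $h'$ and $v_j'$ smooth on $W$. The first two terms are negligible. ∎

### 4.4. Volume controls the class

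**Lemma 4.6.** *Fix a norm on $H^2(\widetilde U,\mathbb R)$. There are constants $C,K>0$ such that, for all $m\in\mathbb Z$ and $y\ge1$,*
$$\|T^mc|_{\widetilde U}\|\le C\,t^{-K}\operatorname{vol}(D_{m+iy}),\qquad t=e^{-2\pi y}.$$

*Proof.* By a partition of unity, lift the vector field generating $t\mapsto e^{-s}t$ to a smooth field on $Y$ tangent to all components of $Y_0\cup E$. Let $\Phi_s$ be its flow. By Gronwall's inequality, $D\Phi_s$ and its inverse are $O(e^{Cs})$.

Let $\sigma$ be the norm of a defining section of $Y_0\cup E$. By tangency, $\sigma$ decreases at most exponentially along the flow. Also $\nu$ is an immersion off $Y_0\cup E$. By the Nullstellensatz applied to its Jacobian minors, the metric pulled back from $X$ is at least a constant times $\sigma^{K'}$ times a fixed metric on $Y$.

Let $\beta$ be a closed $(2n-2)$-form with compact support in $U_{t_1}$, where $t_1=e^{-2\pi}$. By these estimates, its transport to $U_t$ has norm $O(t^{-K})$ in the metric of $X$. Its integral over $D_{m+iy}$ is the pairing of $\beta$ with $T^mc$. Finitely many such forms span the dual of $H^2(\widetilde U,\mathbb R)$. ∎

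### 4.5. End of the proof

Start with any expansion, and write $\tau=x+iy$.

*Step 1: we can make all $k_j\ge0$.* Suppose that $k=\min k_j<0$, and let $j$ be the largest index with $k_j=k$. For fixed $x$ and $y\to\infty$, the index $j$ dominates with phase $i^je^{2\pi ikx}$. All phases occur, so Lemma 4.5 applies. After finitely many repetitions, all $k_j\ge0$ and $k_0=0$.

*Step 2: we can make $k_j\ge1$ for all $j\ge2$.* Otherwise, let $j\ge2$ be the largest index with $k_j=0$. Along the ray $\arg\tau=\vartheta\in(0,\pi)$, it dominates with phase $e^{ij\vartheta}$. Every phase other than $1$ occurs. Apply Lemma 4.5 with $\lambda_0=e^{i\pi/4}$, and repeat.

*Step 3: we can make $k_j\ge s(j-1)$ for all $j$.* Here $s>K$ is a fixed irrational number. For fixed $x$ and integers $m\to\infty$, take
$$\tau=x+m+iy,\qquad |t|=m^{-1/s}.$$
Then $|a_j|\sim m^{\,j-k_j/s}$, and these exponents are pairwise distinct.

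Suppose the largest exponent exceeds $1$. Its index satisfies $j\ge2$, so $k_j\ge1$. This index dominates with phase $e^{2\pi ik_jx}$, which is arbitrary. So we can increase $k_j$. After finitely many repetitions, all exponents are at most $1$.

*Step 4: $Tc=c$.* Along the sequence of Step 3 with $x=0$, we now have $\theta_\tau=O(m)$ locally uniformly. Corollary 4.2 and Lemma 4.6 give
$$\|T^mc|_{\widetilde U}\|=O(m^{1+K/s})=o(m^2).$$
Since $T$ is unipotent, $(T-1)^2c$ vanishes on $\widetilde U$.

Now fix $\tau$. The class $T^mc+T^{-m}c-2c$ vanishes on $U_t$, so it is a combination of components of $E_t$. By the $dd^c$-lemma on $Y_t$, the divisors $D_{\tau+m}+D_{\tau-m}$ are all $dd^c$-cohomologous on $U_t$ to one smooth form. Corollary 4.2, applied to the space $X_t$, bounds their volumes. So $T^mc|_{\widetilde U}$ is bounded, and $(T-1)c$ vanishes on $\widetilde U$.

Thus $(T-1)c$ is a combination of components of $E_t$. These are fixed by $T$, so $(T-1)^2c=0$ and $T^mc+T^{-m}c=2c$. The same argument, applied to $Y_t$ itself, shows that $T^mc$ is bounded. Hence $Tc=c$.

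*Step 5: conclusion.* By Lemma 4.4 there is now an expansion of degree $0$. By Step 1 we can take $k_0=0$. Then $\theta_\tau$ is locally uniformly bounded, so $\operatorname{vol}(D_\tau)$ is bounded as $t\to0$ by Corollary 4.2. By Proposition 2.2, $g$ is Moishezon near $0$. By [Ko, Cor. 16], $X_0$ is Moishezon. ∎

## 5. Proof of Theorem C

Let $C\subset\mathbb P^2$ be the curve $x^4+y^4+z^4=0$, and let $V$ be the total space of $\mathcal O_C(-1)$. The map $(x,y):V\to\mathbb C^2$ is proper. Its fibre over $0$ is the zero section $C$, and its other fibres are finite.

Choose a nonzero class $\xi\in H^1(C,\mathcal O(1))=H^1(C,K_C)$. Sections of $\mathcal O(1)$ are fibrewise linear functions on $V$, so $\xi$ defines a class in $H^1(V,\mathcal O)$. This class vanishes on $C$. It is nonzero on every neighbourhood of $C$, because taking the linear Taylor coefficient along the fibres recovers $\xi$.

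Let $A=\mathbb C/\Lambda$ be an elliptic curve. For $\lambda\in\mathbb C$, let $X_\lambda\to V$ be the principal $A$-bundle defined by the image of $\lambda\xi$ in $H^1(V,\mathcal O/\Lambda)$. The reduced fibre of $X_\lambda\to\mathbb C^2$ over $0$ is $C\times A$. The other reduced fibres are finite disjoint unions of copies of $A$.

Suppose this map is Moishezon near $0$. Then, over a neighbourhood of $C$, some meromorphic function on $X_\lambda$ is nonconstant on the general fibre of $X_\lambda\to V$. Its zero divisor defines a line bundle of some degree $m>0$ on all these fibres.

This line bundle is a section of the torsor $\operatorname{Pic}^m(X_\lambda/V)$, whose class is the image of $m\lambda\xi$. So the germ of $m\lambda\xi$ along $C$ lies in the image of the countable group $H^1(C,\Lambda)$. This can happen for only countably many $\lambda$. Any other $\lambda$ gives the required example. ∎
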